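\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,chngcntr}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{setting}[equation]{Setting}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shG}{\mathscr{G}}
\newcommand{\shK}{\mathscr{K}}
\newcommand{\shT}{\mathscr{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
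\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On the degree of very free rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a two-point version of the Miyaoka--Mori inequality. It determines the least degree of a rational curve through two general points of a variety, up to a factor depending only on the dimension, in terms of slopes of the tangent bundle. As a consequence, two general points of a variety of Fano type are joined by a rational curve whose degree is at most linear in the degree of the variety. On a singular K\"ahler--Einstein Fano variety they are joined by a rational curve of uniformly bounded anticanonical degree.
\end{abstract}

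\maketitle

\tableofcontents

\subsection{Introduction}
The aim of this paper is to make the numerical criteria for rational connectedness quantitative. We show that the obvious lower bound for the degree of a very free rational curve is also an upper bound, up to a factor that depends only on the dimension. We then apply this to singular Fano varieties.

\medskip
\noindent
{\bf Rational curves through one point and through two.}
We work over $\CC$. A class $\alpha\in N_1(Y)_\RR$ on a smooth projective variety is \emph{movable} if it is nonnegative on all effective divisors. For a single point, the basic estimate comes from bend and break.

\begin{theorem}[Miyaoka--Mori, \cite{MM}]\label{MM}
Let $Y$ be a smooth projective variety of dimension $n$, let $H$ be a nef $\RR$-divisor, and let $\alpha$ be the class of a covering family of curves with $K_Y\cdot\alpha<0$. Then a general point of $Y$ lies on a rational curve $\gamma$ with
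\[
H\cdot\gamma\le 2n\,\frac{H\cdot\alpha}{-K_Y\cdot\alpha}.
\]
\end{theorem}

For two points, the degree of the tangent bundle has to be replaced by its minimal slope
\[
\mu(\alpha)=\inf_{0\ne\shG\subseteq\Omega_Y^1}\ \frac{-c_1(\shG)\cdot\alpha}{\rk\shG}.
\]
Campana and P\u{a}un \cite{CP} proved that $Y$ is rationally connected as soon as $\mu(\alpha)>0$ for some movable class. This extends the theorem of Bogomolov and McQuillan \cite{BM} (see also \cite{KST}), in which $T_Y$ is assumed ample along a curve. The conclusion is equivalent to the existence of a \emph{very free} curve, meaning a morphism $\gamma\colon\PP^1\to Y$ with $\gamma^*T_Y$ ample. The deformations of such a curve join any two general points.

These proofs produce rational curves on successive quotients of $Y$, and then lift them by the theorem of Graber, Harris and Starr \cite{GHS}. Bogomolov and McQuillan observe that the degree of the resulting curves can be bounded effectively, but the inequality they give concerns a single point. For smooth Fano varieties there is the explicit bound of Koll\'ar, Miyaoka and Mori \cite{KMM}, which uses smoothness in an essential way. To our knowledge, the following has remained open.

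\begin{problem}\label{problem}
Does Theorem \ref{MM} have an analogue for rational curves through two general points?
\end{problem}

Our main result is that it does, with a bound of exactly the same shape.

\begin{theorem}\label{main}
For every $n\ge1$ there is a constant $c(n)$ with the following property. Let $Y$ be a smooth projective variety of dimension $n$, let $H$ be a nef and big $\RR$-divisor, and let $\alpha$ be a movable class with $\mu(\alpha)>0$. Then $Y$ contains a very free curve $\gamma$ with
\[
H\cdot\gamma\le c(n)\,\frac{H\cdot\alpha}{\mu(\alpha)}.
\]
\end{theorem}

The class of a very free curve is movable and has $\mu\ge1$, so only the constant can be improved. Let $e(H)$ be the infimum of $H\cdot\gamma$ over very free curves, and let $s(H)$ be the infimum of $H\cdot\alpha/\mu(\alpha)$ over movable classes with $\mu(\alpha)>0$. Then every rationally connected $Y$ satisfies
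\[
s(H)\le e(H)\le c(n)\,s(H).
\]
In the situation of \cite{BM} we obtain the following. The genus of $C$ does not appear in the bound.

\begin{corollary}\label{curve}
Let $Y$ and $H$ be as in Theorem \ref{main}, and let $u\colon C\to Y$ be a morphism from a smooth projective curve such that $u^*T_Y$ is ample. Then $Y$ contains a very free curve $\gamma$ with
\[
H\cdot\gamma\le c(n)\,\frac{\deg u^*H}{\mu_{\min}(u^*T_Y)}\le n\,c(n)\deg u^*H.
\]
\end{corollary}

The statement that lends itself to induction is a version for pairs. This is our main technical result.

\begin{theorem}\label{main_pairs}
For every $n\ge1$ and $\eps>0$ there is a constant $c(n,\eps)$ with the following property. Let $Y$ be a smooth projective variety of dimension $n$. Let $\Delta$ be a $\QQ$-divisor with simple normal crossings support and coefficients in $[0,1-\eps]$, such that $K_Y+\Delta$ is pseudo-effective. If $\alpha$ is a movable class with $\mu(\alpha)\ge1$, then $Y$ contains a very free curve $\gamma$ with
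\[
\Delta\cdot\gamma\le c(n,\eps)\bigl(1+(K_Y+\Delta)\cdot\alpha\bigr).
\]
\end{theorem}

In the proof, we rescale $\Delta$ so that $K_Y+\Delta$ defines a fibration. We find a very free curve on the base by induction, and we lift it. Birkar's theorems \cite{Birkar21}, \cite{Birkar23} bound the general fiber and the singularities of the base; towers of this kind are familiar from \cite{BDS} and \cite{Birkar23}. The main issue is that the lifting step must be \emph{linear} in the degree. We achieve this by controlling direct images of pluri-anticanonical sheaves, using the minimal-twist argument of Popa and Schnell \cite{PS}, and by tracking degrees in the method of \cite{GHS} and \cite{dJS}. Since they come from boundedness theorems, our constants are not explicit.

\medskip
\noindent
{\bf Applications.}
A normal projective variety $X$ is of \emph{Fano type} if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. Such varieties are rationally connected by Zhang \cite{Zhang} and Hacon--McKernan \cite{HM}. We get a quantitative form of this theorem that does not depend on the singularities.

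\begin{theorem}\label{fano_type}
Let $X$ be a variety of Fano type of dimension $n$, and let $H$ be an ample Cartier divisor. Then two general points of $X$ are joined by an irreducible rational curve $\gamma$ with
\[
H\cdot\gamma\le n\,c(n)\,H^n.
\]
\end{theorem}

Linear growth is optimal, as one sees from $\shO(a,1)$ on $\PP^1\times\PP^{n-1}$. Under a stability hypothesis the bound becomes uniform.

\begin{theorem}\label{KE}
Let $X$ be a klt Fano variety of dimension $n$ whose tangent sheaf is semistable with respect to $-K_X$. Then two general points of $X$ are joined by an irreducible rational curve $\gamma$ with $-K_X\cdot\gamma\le n\,c(n)$.
\end{theorem}

By \cite{DGP}, this applies whenever $X$ has a K\"ahler--Einstein metric. For $n\ge2$ these varieties form an unbounded family.

\medskip
\noindent
{\bf Conventions.}
The letter $c$ denotes a constant that depends only on the data fixed in the statement being proved, and it may change from line to line. We write $D\preceq D'$ if $D'-D$ is pseudo-effective, and $\Exc(g)$ for the reduced exceptional divisor of a birational morphism $g$. Boundaries have rational coefficients. A pair is $\eps$-lc if all of its log discrepancies are at least $\eps$. A \emph{fibration} is a surjective morphism of normal projective varieties with connected fibers.

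If $W$ is smooth, then a section $\sigma$ of a fibration $W\to\PP^1$ lies in the smooth locus of the fibration. We call it a \emph{very free section} if $\sigma^*T_{W/\PP^1}$ is ample. A general deformation of a very free curve avoids any given subset of codimension two, and is not contained in any given divisor \cite[II.3]{Kollar}. After such a deformation, very free curves and sections can be lifted or pushed forward along birational morphisms of smooth varieties, and they remain very free.

\subsection{Effective generation for direct images on Fano fibrations}
In this section we bound the height of a Fano fibration over $\PP^1$ linearly in terms of its log canonical class.

\begin{setting}\label{setting}
Fix $k\ge1$ and $\eps>0$. Let $\pi\colon V\to\PP^1$ be a fibration with general fiber $F$ of dimension $k$, such that $P:=-K_{V/\PP^1}$ is $\QQ$-Cartier and $\pi$-ample. Let $(V,\Delta)$ be an $\eps$-lc pair with
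\[
K_{V/\PP^1}+\Delta\sim_\QQ\nu F,\qquad\text{that is,}\qquad\Delta\sim_\QQ P+\nu F.
\]
\end{setting}

\noindent
{\bf Background.}
The general fiber is controlled by the following.

\begin{theorem}[Birkar, {\cite[Theorems 1.1 and 1.8]{Birkar21}}]\label{BAB}
There are an integer $m\ge1$ and a rational number $\eta\in(0,1)$, depending only on $k$ and $\eps$, with the following properties. Let $(F,\Delta_F)$ be a projective $\eps$-lc pair of dimension $k$, with $-K_F$ ample and $K_F+\Delta_F\sim_\QQ0$. Then:
\begin{enumerate}
\item $-mK_F$ is a very ample Cartier divisor, whose degree and number of sections are bounded in terms of $k$ and $\eps$;
\item $(F,\Delta_F+\eta D)$ is klt for every effective $D\sim_\QQ-K_F$.
\end{enumerate}
\end{theorem}

We use Kawamata--Viehweg vanishing in a form that ignores the special fibers.

\begin{lemma}\label{vanishing}
In Setting \ref{setting}, let $\Theta$ be an effective $\QQ$-Cartier $\QQ$-divisor, and let $L$ be a $\QQ$-Cartier integral divisor. Assume that over the generic point of $\PP^1$ the pair $(V,\Theta)$ is klt and $L$ is Cartier. If $L-K_V-\Theta$ is ample, then $H^1(\PP^1,\pi_*\shO_V(L))=0$.
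\end{lemma}

\begin{proof}
On a log resolution $g\colon W\to V$, set $N=K_W+\lceil g^*(L-K_V-\Theta)\rceil$. Then $H^1(W,N)=0$, and so $\shF=(\pi g)_*\shO_W(N)$ has $H^1(\PP^1,\shF)=0$. Since $g_*N=L-\lfloor\Theta\rfloor$, we have $\shF\subseteq\pi_*\shO_V(L)$. By assumption the two sheaves agree at the generic point, so the quotient has finite support.
\end{proof}

\noindent
{\bf The linear bound.}
Perturbing the boundary within the klt range of the general fiber is a known way to control $-K_{V/\PP^1}$; see \cite{Jiang} and \cite{CoP}. We combine it with the argument in \cite[\S2]{PS}, where the least twist that makes a direct image globally generated is fed back into a vanishing theorem.

\begin{proposition}\label{generation}
In Setting \ref{setting} we have $\nu\ge0$. For every integer $l>2m\nu/\eta$, the divisor $L=mP+lF$ is ample, the bundle $\pi_*\shO_V(L)$ is globally generated, and
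\[
L^{k+1}\le2(k+1)\,l\,(L^k\cdot F).
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} Suppose that $\Theta\sim_\QQ P+\nu'F$ is effective, and that $(V,\Theta)$ is klt over the generic point. We claim that $\nu'\ge0$. Since $K_V\sim-P-2F$, we have
\[
-2F-K_V-(1-\theta)\Theta\sim_\QQ\theta P-(1-\theta)\nu'F.
\]
If $\nu'<0$, this is ample for small rational $\theta>0$. Lemma \ref{vanishing} then gives $H^1(\PP^1,\shO(-2))=0$, which is false.

Taking $\Theta=\Delta$ shows that $\nu\ge0$. If $D\sim_\QQ P-bF$ is effective, then Theorem \ref{BAB} lets us take $\Theta=(1-\eta)\Delta+\eta D$. This gives
\begin{equation}\label{max_slope}
b\le\nu/\eta.
\end{equation}

\noindent
\emph{Step 2.} Let $\shE=\pi_*\shO_V(mP)$, and let $l_0$ be the smallest integer such that $\shE(l_0)$ is globally generated. The divisor $mP+l_0F$ is $\pi$-ample and has no base points on a general fiber, so it is nef. Therefore $P+uF$ is ample for every $u>l_0/m$.

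We now apply Lemma \ref{vanishing} to the divisor $mP+(l_0-2)F$, with $\Theta=(1+\eta)\Delta$. The relevant difference is
\[
mP+(l_0-2)F-K_V-\Theta\sim_\QQ(m-\eta)P+\bigl(l_0-(1+\eta)\nu\bigr)F.
\]
If it were ample, we would have $H^1(\PP^1,\shE(l_0-2))=0$. Then $\shE(l_0-1)$ would be globally generated, against the choice of $l_0$. Hence
\[
l_0-(1+\eta)\nu\le\Bigl(1-\frac{\eta}{m}\Bigr)l_0,
\]
and so $l_0\le2m\nu/\eta$. This proves the assertions about ampleness and generation.

\noindent
\emph{Step 3.} By \eqref{max_slope}, the divisor $L-2lF=mP-lF$ is not big. The bound on $L^{k+1}$ therefore follows from Siu's criterion \cite[Theorem 2.2.15]{Lazarsfeld}, applied to the nef divisors $L$ and $2lF$.
\end{proof}

\subsection{Very free sections of linearly bounded degree}
Next we turn the height bound into a bound for the degree of a section.

\medskip
\noindent
{\bf Pull-backs of a fixed family.}
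Fix a fibration $\varphi\colon\cX\to S$ of smooth projective varieties, whose general fiber is rationally connected of dimension $k\ge1$. Fix very ample divisors on $\cX$ and $S$, and use them to measure the degrees of maps from curves. Let $S^\circ\subseteq S$ be a nonempty open set over which $\varphi$ is smooth. If $v\colon C\to S$ is a map from a smooth projective curve whose image meets $S^\circ$, we write $X_v$ for the component of $\cX\times_SC$ that dominates $C$.

\begin{lemma}\label{teeth}
For every $r\ge1$ there is a number $e_r$ with the following property. Given $s\in S^\circ$, points $x_1,\dots,x_r\in\cX_s$, and distinct points $y_1,\dots,y_r\in\PP^1$, there is a morphism $\ell\colon\PP^1\to\cX_s$ of degree at most $e_r$ with
\[
\ell(y_i)=x_i\qquad\text{and}\qquad H^1\bigl(\PP^1,\ell^*T_{\cX_s}(-r-1)\bigr)=0.
\]
\end{lemma}

\begin{proof}
There is a very free curve through the $x_i$ \cite[IV.3.9 and IV.3.11]{Kollar}. Precomposing it with a suitable self-map of $\PP^1$ of degree at least $r$ gives a morphism with both properties. Because of the vanishing, this morphism deforms along with $(s,x_i,y_i)$. The data that admit a solution of degree at most $e$ thus form an open set. These open sets increase with $e$ and cover a noetherian space.
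\end{proof}

The next lemma is the comb construction of Koll\'ar, Miyaoka and Mori \cite[II.7]{Kollar}, combined with N\'eron's smoothening process, and with a count of the teeth.

\begin{lemma}\label{comb}
Let $C$ be a smooth projective curve of genus $g$, and let $\sigma\colon C\to\cX$ be a morphism such that $v=\varphi\sigma$ meets $S^\circ$. Then there are a resolution $W\to X_v$ that is an isomorphism over $v^{-1}(S^\circ)$, a section $\sigma'$ of $W\to C$, and a point $p\in C$, such that
\[
H^1\bigl(C,\sigma'^*T_{W/C}(-2p)\bigr)=0\qquad\text{and}\qquad\deg\sigma'\le c\,(\deg\sigma+g+1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $d=\deg\sigma$. Let $\shK$ be the cokernel of the injection $v^*\Omega_S^1\to\sigma^*\Omega_\cX^1$. Let $\tau$ be the length of its torsion, and $\shK'$ its torsion-free quotient. We have $\deg\shK=\deg\sigma^*K_{\cX/S}\le cd$. Since $\Omega_\cX^1(2)$ is globally generated, every quotient bundle of $\shK'$ has slope at least $-2d$. It follows that $\tau\le cd$, and that every line subbundle of $\shK'$ has degree at most $cd$.

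Consider a point of $C$ at which the torsion has length $a>0$, and let $w$ be a local coordinate there. Choose analytic coordinates $z$ on the fibers of $\cX\times C\to C$ that vanish along $\sigma$. After diagonalizing the Jacobian matrix over $\CC\{w\}$, the equations of $\cX\times_SC$ take the form
\[
w^{a_i}z_i+O(z^2)=0\quad(1\le i\le\dim S),\qquad\textstyle\sum a_i=a.
\]
Blow up the point of the section $a+1$ times, so that $z=w^{a+1}z'$. The strict transform has equations $z_i'+w(\cdots)=0$, and so it is smooth over $C$ along the section.

We do this at every point of the torsion, and then resolve the remaining singularities. The result is a model $W$ for which
\[
\shT:=\sigma^*T_{W/C}\simeq\shK'^\vee(-N),\qquad N\ge0,\quad\deg N\le2\tau.
\]
By Serre duality, there is an integer $m_0\le c(d+g+1)$ such that $H^1(C,\shT\otimes M)=0$ for all line bundles $M$ of degree at least $m_0$. In particular $h^1(\shT)\le km_0$.

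\noindent
\emph{Step 2.} Let $b=(k+1)m_0+2$, and choose distinct points $p,p_1,\dots,p_b$ in $v^{-1}(S^\circ)$. Blow up $C\times\mathbb A^b$ along the subvarieties $\{p_j\}\times\{t_j=0\}$, and denote the exceptional divisors by $E_j$. The fiber $C_0$ over the origin is $C$ with $b$ rational teeth. Using Lemma \ref{teeth} with $r=1$, we extend $\sigma$ to a $C$-morphism $\sigma_0\colon C_0\to W$ that is very free in the fiber on each tooth. Then $h^1(\sigma_0^*T_{W/C})=h^1(\shT)$.

Consider the scheme of $C$-morphisms from the fibers of this family to $W$. At $\sigma_0$ it has dimension at least $\chi(\sigma_0^*T_{W/C})+b$, and its fiber over the origin has dimension at most $h^0(\sigma_0^*T_{W/C})$. So on some component through $\sigma_0$, the set $J$ of indices with $t_j\not\equiv0$ has at least $b-km_0=m_0+2$ elements.

Twist $T_{W/C}$ by $\sum_{j\in J}E_j-2p$. On each tooth of $C_0$ the resulting bundle is globally generated. On $C$ it is $\shT(\sum_{j\in J}p_j-2p)$, which has no $H^1$. It therefore has no $H^1$ on $C_0$, nor on the general member of our component. The domain of that member is $C$ together with the teeth $j\notin J$, and it does not meet $E_j$ for $j\in J$. Its restriction to $C$ is the desired section, and has degree at most $d+be_1$.
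\end{proof}

The idea of the next proof is due to Graber, Harris and Starr, and to de Jong and Starr: one makes a multisection flexible, and then degenerates it so that a section splits off.

\begin{proposition}\label{family}
After shrinking $S^\circ$, there is a constant $c$ with the following property. For every $u\colon\PP^1\to S$ meeting $S^\circ$, some resolution of $X_u$ has a very free section of degree at most $c(\deg u+1)$.
\end{proposition}

\begin{proof}
Put $h=\deg u+1$. By Lemma \ref{comb}, it suffices to lift $u$ to a morphism $\PP^1\to\cX$ of degree at most $ch$.

\noindent
\emph{Step 1.} Fix a subvariety $S'\subset\cX$ that is generically finite over $S$. The polarization of $S$ pulls back to a big divisor on $S'$. A multiple of it is therefore linearly equivalent to the polarization of $\cX$ plus an effective divisor. Shrink $S^\circ$ so that it avoids the image of this effective divisor, and so that $S'$ is finite and \'etale over $S^\circ$.

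Let $C$ be the normalization of a component of $S'\times_S\PP^1$ that dominates $\PP^1$. The projection $x\colon C\to\PP^1$ has degree $r\le c$, and the map $C\to\cX$ has degree at most $ch$. The complement of $u^{-1}(S^\circ)$ has at most $ch$ points, so $C$ has genus $g\le ch$. If $r=1$ we are done, so assume that $r\ge2$. By Lemma \ref{comb}, we have a resolution $W$ of $X_{u\circ x}$ and a section $\sigma$ of $W\to C$ with
\[
H^1(C,\sigma^*T_{W/C})=0\qquad\text{and}\qquad\deg\sigma\le ch.
\]

\noindent
\emph{Step 2.} Embed $C$ by a line bundle of degree $2g+1$. A general linear combination $y$ of the affine coordinates is a primitive element for $\CC(C)$ over $\CC(x)$. Thus $C$ is the normalization of a curve $\Phi(x,y)=0$ in $\PP^1\times\PP^1$, of degree $r$ in $y$ and of degree $q\le2g+1$ in $x$.

Let $D(x)$ be the discriminant of $\Phi$ with respect to $y$, a form of degree $(2r-2)q$. Let $\Sigma\subset\PP^1$ consist of the zeros of $D$ and the points outside $u^{-1}(S^\circ)$. Choose a form $\Psi(x)$ of degree $2\deg D-q$, with simple zeros that lie outside $\Sigma$. Then choose a general form $G(y)$ of degree $r$. Consider the pencil
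\[
\Psi(x)\,\Phi(x,y)+t\,D(x)^2\,G(y)=0.
\]
Let $\cP\to\PP^1_t$ be its total space, and $\cC$ the normalization of $\cP$.

We describe $\cC$ over a small disc $\DD$ around $t=0$. Away from $x\in\Sigma$, the central fiber of $\cP$ is the union of $C$ and the lines $\ell_j$ defined by the zeros of $\Psi$. Each line meets $C$ transversally in $r$ points. Since $D^2G$ does not vanish at these points, $\cP$ is smooth along this part of the central fiber.

Now let $U$ be a small disc around a point of $\Sigma$, and let $C_U$ be its preimage in $C$. After a change of the coordinate $y$, the leading coefficient of $\Phi$ is a unit on $U$. Then $y$ is holomorphic on $C_U$, and $\Phi_y=\partial\Phi/\partial y$ divides $D$ there. Substitute $y+\Phi_yz$ for $y$ in the pencil, and divide by $\Psi\Phi_y^2$. We get an equation
\[
z+z^2(\cdots)+t(\cdots)=0
\]
with holomorphic coefficients, which the implicit function theorem solves for $z$. This gives a finite map $C_U\times\DD\to\cP$ over $U\times\DD$. It is generically injective, and both sides have degree $r$ over $U\times\DD$. It is therefore the normalization.

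To sum up, the central fiber of $\cC$ is the nodal curve $C^+=C\cup\bigcup\ell_j$. Over each disc $U$ the family is the product $C_U\times\DD$, compatibly with $x$.

\noindent
\emph{Step 3.} Define $\cW\to\cC|_\DD$ by gluing $\cX\times_S\cC$ over $x\notin\Sigma$ to $W|_{C_U}\times\DD$ over the discs $U$. By Lemma \ref{teeth}, we can extend $\sigma$ over each $\ell_j$ to get a section $\sigma^+$ over $C^+$. It lies in the locus where $\cW\to\cC$ is a submersion. For $\shT=(\sigma^+)^*T_{\cW/\cC}$, the exact sequence
\[
0\to\bigoplus_j\shT|_{\ell_j}(-r)\to\shT\to\sigma^*T_{W/C}\to0
\]
shows that $H^1(C^+,\shT)=0$. So $\sigma^+$ extends to the nearby fibers. For all small $t$, we obtain a morphism $\cC_t\to\cX$ that lifts $u\circ x$ and has degree at most
\[
\deg\sigma+e_r\deg\Psi\le ch.
\]

\noindent
\emph{Step 4.} Such morphisms are parametrized by a scheme of finite type over $\PP^1_t$, and we have just shown that it dominates $\PP^1_t$. Hence there are a finite cover $B\to\PP^1_t$ by a smooth curve and a rational map $\cC\times_{\PP^1_t}B\dashrightarrow\cX$ over $S$, of degree at most $ch$ on the general fiber.

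If $y_0$ is a zero of $G$, then the line $y=y_0$ is a component of multiplicity one of the fiber of $\cP$ over $t=\infty$. The surface $\cC\times_{\PP^1_t}B$ is therefore smooth at the generic point of a copy of this line, and the rational map is defined there. Its restriction to the line is a lift of $u$. On a resolution of the rational map, the line is a component of a fiber over $B$. So the lift has degree at most $ch$.
\end{proof}

\begin{corollary}\label{height}
Fix integers $N$ and $d$. Let $V_1\subset\PP^N\times\PP^1$ be a variety of dimension $k+1\ge2$, whose general fiber over $\PP^1$ is a rationally connected variety of degree at most $d$. Let $H_1$ be the hyperplane class of $\PP^N$. Then some resolution of $V_1$ has a very free section $\sigma$ with
\[
H_1\cdot\sigma\le c\,(H_1^{k+1}\cdot V_1+1).
\]
\end{corollary}

\begin{proof}
The family $V_1$ defines a map of degree $H_1^{k+1}\cdot V_1$ from $\PP^1$ to the Chow variety. We argue by noetherian induction. It is enough to find, in each irreducible closed subset $S_0$ of the Chow variety, a nonempty open set such that the assertion holds for all maps whose generic point lands in it.

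We may assume that the general point of $S_0$ is an integral rationally connected variety, since otherwise an open subset of $S_0$ contains no such point. Resolve $S_0$ and the universal cycle to obtain $\varphi\colon\cX\to S$. The Chow polarization is big on $S$. As in Step 1 above, it therefore bounds the degree of all curves that meet a suitable open set, up to a constant factor. Now apply Proposition \ref{family}.
\end{proof}

\noindent
{\bf Fano fibrations.}
For the induction we also have to bound how often the section meets exceptional divisors.

\begin{proposition}\label{lifting}
In Setting \ref{setting}, every sufficiently high resolution $g\colon W\to V$ has a very free section $\sigma$ with
\[
\bigl(g_*^{-1}\Delta+\Exc(g)\bigr)\cdot\sigma\le c\,(\nu+1),
\]
where $c$ depends only on $k$ and $\eps$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Take $l=\lfloor2m\nu/\eta\rfloor+1\le c(\nu+1)$. Set $L=mP+lF$ and $L'=L+lF$. By Proposition \ref{generation}, both are ample and $L'^{\,k+1}\le cl$. Since $P=(L-lF)/m$ and $l\ge m\nu$, we also have $K_V\preceq L'$ and $\Delta\preceq L'$.

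Choose sections $s_0,\dots,s_N$ of $L$ that form a basis of $\pi_*\shO_V(L)$ at the generic point. They map $V$ birationally onto a variety $V_1\subset\PP^N\times\PP^1$, whose general fiber is $F$ embedded by $|-mK_F|$. This fiber is rationally connected by \cite{Zhang}. After a general linear change, $s_0,\dots,s_k$ define a generically finite rational map to $\PP^k\times\PP^1$.

On a sufficiently high resolution both maps are morphisms. Call the second one $p\colon W\to\PP^k\times\PP^1$. Let $H_1$ and $H_2$ be the pull-backs of the hyperplane classes of $\PP^N$ and $\PP^k$. Then $H_2\preceq H_1\preceq g^*L$, and so $H_1^{k+1}\le cl$. By Corollary \ref{height}, if $W$ is high enough, it has a very free section with
\[
H_2\cdot\sigma\le H_1\cdot\sigma\le cl.
\]

\noindent
\emph{Step 2.} The divisor $A=H_1+H_2+lF$ is base point free, defines a birational morphism, and satisfies $A\preceq2g^*L'$. For such a divisor and any reduced divisor $E$, \cite[Lemma 3.2]{HMX} gives
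\[
E\cdot A^k\le2^{k+1}\vol\bigl(K_W+E+(4k+6)A\bigr).
\]
For $E=\Exc(g)$, pushing forward to $V$ bounds this volume by $\vol(cL')\le cl$. We also have $g_*^{-1}\Delta\cdot A^k\le g^*L'\cdot A^k\le cl$. So the divisor $\Gamma=g_*^{-1}\Delta+\Exc(g)$ satisfies $\Gamma\cdot A^k\le cl$. Expanding $A^k$, we find that
\[
\Gamma\cdot H_2^k\le cl\qquad\text{and}\qquad\Gamma\cdot H_2^{k-1}\cdot F\le c.
\]

\noindent
\emph{Step 3.} The ramification divisor $R\sim K_W+(k+1)H_2+2F$ of $p$ contains every divisor contracted by $p$. Since the coefficients of $\Gamma$ are at most $1$,
\[
\Gamma\le p^*p_*\Gamma+R\equiv(\Gamma\cdot H_2^{k-1}\cdot F)\,H_2+(\Gamma\cdot H_2^k)\,F+R.
\]
The class of $\sigma$ is movable, with $F\cdot\sigma=1$ and $K_W\cdot\sigma\le-2$. Therefore $\Gamma\cdot\sigma\le cl$.
\end{proof}

\subsection{Very free curves on log pairs}
We now carry out the induction.

\medskip
\noindent
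{\bf Background.}
Let $(V,\Delta)$ be a klt pair, and $f\colon V\to Z$ a fibration with $K_V+\Delta\sim_\QQ0$ over $Z$. The canonical bundle formula \cite{Kawamata}, \cite{Ambro} reads
\[
K_V+\Delta\sim_\QQ f^*(K_Z+B_Z+M_Z).
\]
The discriminant $B_Z$ is effective. The moduli part $M_Z$ is the trace of a b-divisor whose trace on every sufficiently high model of $Z$ is nef. This b-divisor depends only on the crepant birational class of the generic fiber. We need the following case of Birkar's solution to a conjecture of Shokurov.

\begin{theorem}[Birkar, {\cite[Theorem 1.1]{Birkar23}}]\label{base}
For every $n$ and $\eps>0$ there is a $\delta>0$ with the following property. If $(V,\Delta)$ as above is $\eps$-lc of dimension $n$, and $-K_V$ is big over $Z$, then all coefficients of $B_Z$ are at most $1-\delta$.
\end{theorem}

We also need two elementary lemmas. For a birational morphism $\rho\colon Y'\to Y$ of smooth projective varieties, the class $\rho^*\alpha$ is defined by $D\cdot\rho^*\alpha=\rho_*D\cdot\alpha$.

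\begin{lemma}\label{slopes}
Let $\alpha$ be a movable class on $Y$ with $\mu(\alpha)\ge1$. Let $\rho\colon Y'\to Y$ be as above, and let $f\colon Y'\to Z$ be a fibration onto a smooth variety of positive dimension. Then $f_*\rho^*\alpha$ is movable, and $\mu(f_*\rho^*\alpha)\ge1$.
\end{lemma}

\begin{proof}
The class is clearly nonnegative on effective divisors. Given $\shG\subseteq\Omega_Z^1$, let $\shG'\subseteq\Omega_{Y'}^1$ be the saturation of the image of $f^*\shG$. Then $c_1(\shG')-f^*c_1(\shG)$ is effective, and $\rho_*\shG'$ is a subsheaf of $\Omega_Y^1$. Hence
\[
c_1(\shG)\cdot f_*\rho^*\alpha\le c_1(\shG')\cdot\rho^*\alpha=c_1(\rho_*\shG')\cdot\alpha\le-\rk\shG.\qedhere
\]
\end{proof}

\begin{lemma}\label{compare}
Let $(Y,\Delta)$ be a projective log smooth pair with coefficients at most $1-\eps$. Let $q\colon W\to Y$ be a birational morphism from a smooth projective variety, and put $\Gamma=q_*^{-1}\Delta+\Exc(q)$. If $\sigma$ is a very free curve on $W$ with $K_W\cdot\sigma\le q^*(K_Y+\Delta)\cdot\sigma$, then
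\[
q^*\Delta\cdot\sigma\le(1+\eps^{-1})\,\Gamma\cdot\sigma.
\]
\end{lemma}

\begin{proof}
Write $E=K_W+\Gamma-q^*(K_Y+\Delta)$. The coefficient of an exceptional divisor $G$ in $E$ is its log discrepancy. This is at least $\eps\ord_G\Delta$, because $(Y,(1+\eps)\Delta)$ is log canonical. So $q^*\Delta\le\Gamma+\eps^{-1}E$. The hypothesis says that $E\cdot\sigma\le\Gamma\cdot\sigma$.
\end{proof}

\noindent
{\bf Main technical result.}

\begin{proof}[Proof of Theorem \ref{main_pairs}]
We use induction on $n$, for all $\eps$ at once. We may assume that $\eps\le1/2$ is rational.

\noindent
\emph{Step 1.} We first reduce to the case where $\Delta$ is big and $K_Y+\Delta$ is not. Adding a small multiple of a general very ample divisor to $\Delta$ increases $(K_Y+\Delta)\cdot\alpha$ by at most $1$. So we may assume that $\Delta$ contains such a divisor.

Let $t\le1$ be the smallest nonnegative number for which $K_Y+t\Delta$ is pseudo-effective. It is positive because $K_Y\cdot\alpha\le-1$, and it is rational by \cite[Corollary 1.1.5]{BCHM}. Moreover
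\[
1+(K_Y+t\Delta)\cdot\alpha=1+(1-t)K_Y\cdot\alpha+t(K_Y+\Delta)\cdot\alpha\le t\bigl(1+(K_Y+\Delta)\cdot\alpha\bigr).
\]
The assertion for $t\Delta$ therefore implies the assertion for $\Delta$, with the same constant. We replace $\Delta$ by $t\Delta$.

\noindent
\emph{Step 2.} By \cite{BCHM}, the pair $(Y,\Delta)$ has a good minimal model $(X,\Delta_X)$. Let $X\to Z_0$ be its Iitaka fibration, so that $\dim Z_0<n$. Choose a log resolution $Z\to Z_0$ of the discriminant, and a log resolution $\rho\colon Y'\to Y$ of $\Delta$ with a morphism $f\colon Y'\to Z$, such that:
\begin{enumerate}
\item the moduli part has nef trace on $Z$;
\item every prime divisor on $Y'$ whose image in $Z$ has codimension at least two is $\rho$-exceptional.
\end{enumerate}
The second condition is achieved by flattening, as in \cite[Lemma 7.3]{Viehweg}. Put
\[
\Delta'=\rho_*^{-1}\Delta+(1-\eps)\Exc(\rho).
\]
Then $(Y',\Delta')$ is $\eps$-lc, the divisor $\Delta'$ is big, and $K_{Y'}+\Delta'-\rho^*(K_Y+\Delta)$ is effective and exceptional.

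Take a good minimal model of $(Y',\Delta')$ over $Z$, and let $Z_1\to Z$ be its relative log canonical model. Over the open set where $Z\to Z_0$ is an isomorphism, this minimal model and $X$ are both weak log canonical models of $(Y',\Delta')$. They are therefore crepant birational there, and $Z_1\to Z$ is birational. Since $\Delta'$ is big, the minimal model is of Fano type over $Z_1$. Let $V$ be its anticanonical model over $Z_1$, which exists by \cite{BCHM}.

In this way we obtain a birational contraction $Y'\dashrightarrow V$. The pair $(V,\Delta_V)$ is $\eps$-lc, the divisor $-K_V$ is ample over $Z_1$, and $K_V+\Delta_V\sim_\QQ0$ over $Z_1$.

\noindent
\emph{Step 3.} Let $B$ and $M$ be the push-forwards to $Z$ of the discriminant and the moduli part of $V\to Z_1$. By the comparison with $X$, the divisor $M$ is nef. For the same reason, $B$ is supported on the exceptional divisor of $Z\to Z_0$ and the strict transform of $B_{Z_0}$, so it has simple normal crossings support. By Theorem \ref{base}, its coefficients are at most $1-\delta$, where $\delta\le1/2$ depends only on $n$ and $\eps$. Since $K_V+\Delta_V$ is $\QQ$-linearly equivalent to an effective divisor, so is $K_Z+B+M$.

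Let $Z^\circ\subseteq Z$ be an open set, with complement of codimension at least two, over which $f$ is flat and $Z_1\to Z$ is an isomorphism. By construction,
\begin{equation}\label{formula}
K_{Y'}+\Delta'\sim_\QQ f^*(K_Z+B+M)+E,
\end{equation}
where $E$ is effective over $Z^\circ$. By (2), the negative part of $E$ is $\rho$-exceptional. Intersecting with $\rho^*\alpha$ gives
\[
(K_Z+B+M)\cdot f_*\rho^*\alpha\le(K_Y+\Delta)\cdot\alpha.
\]

Suppose that $\dim Z>0$. Take a small ample $\QQ$-divisor $A$, and a general $\Theta\sim_\QQ M+A$ with small coefficients. By Lemma \ref{slopes}, the induction hypothesis applies to the pair $(Z,B+\Theta)$ and the class $f_*\rho^*\alpha$, with $\delta$ in place of $\eps$. It gives a very free curve $\beta\colon\PP^1\to Z$ with
\begin{equation}\label{nu}
\nu:=(B+M)\cdot\beta\le c\,\bigl(1+(K_Y+\Delta)\cdot\alpha\bigr).
\end{equation}
If $Z$ is a point, we let $\beta$ be the constant map. Then \eqref{nu} holds with $\nu=0$.

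\noindent
\emph{Step 4.} We take $\beta$ general in its family. Its image then lies in $Z^\circ$, and we can form
\[
Y_\beta=Y'\times_Z\PP^1\qquad\text{and}\qquad V_\beta=V\times_Z\PP^1.
\]
The evaluation map of the family is smooth \cite[II.3.5]{Kollar}. So $Y_\beta$ and $V_\beta$ are general fibers of varieties that are smooth over $Y'$ and $V$ respectively. This has the following consequences:
\begin{itemize}
\item $Y_\beta$, with the pull-back $\Delta_\beta$ of $\Delta'$, is log smooth with coefficients at most $1-\eps$;
\item $Y_\beta\dashrightarrow V_\beta$ is a birational contraction;
\item $V_\beta$, with the pull-back of $\Delta_V$, is as in Setting \ref{setting}, with $k=n-\dim Z$ and with the number $\nu$ from \eqref{nu};
\item $K_{Y_\beta}+\Delta_\beta\succeq(\nu-2)F$, by \eqref{formula}.
\end{itemize}

Apply Proposition \ref{lifting} to a resolution $W$ of $V_\beta$ that admits a morphism $q\colon W\to Y_\beta$. Every $q$-exceptional divisor is exceptional over $V_\beta$. So we get a very free section $\sigma$ with
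\[
\bigl(q_*^{-1}\Delta_\beta+\Exc(q)\bigr)\cdot\sigma\le c(\nu+1).
\]
Since $\nu\ge0$, we have $K_W\cdot\sigma\le-2\le q^*(K_{Y_\beta}+\Delta_\beta)\cdot\sigma$. Lemma \ref{compare} now shows that $q^*\Delta_\beta\cdot\sigma\le c(\nu+1)$.

\noindent
\emph{Step 5.} For general $\sigma$, the composition $q\sigma$ is a very free section of $Y_\beta$. It defines a curve $\gamma\colon\PP^1\to Y'$ along which $f$ is smooth. The exact sequence
\[
0\to\gamma^*T_{Y'/Z}\to\gamma^*T_{Y'}\to\beta^*T_Z\to0
\]
shows that $\gamma$ is very free, and by Step 4 we have $\Delta'\cdot\gamma\le c(\nu+1)$.

Finally, $K_{Y'}\cdot\gamma<0\le\rho^*(K_Y+\Delta)\cdot\gamma$ and $\rho_*^{-1}\Delta+\Exc(\rho)\le2\Delta'$. A second application of Lemma \ref{compare} gives $\rho^*\Delta\cdot\gamma\le c(\nu+1)$. By \eqref{nu}, the image in $Y$ of a general deformation of $\gamma$ is the curve we want.
\end{proof}

The statement without boundary follows at once.

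\begin{proof}[Proof of Theorem \ref{main}]
Rescale $\alpha$ so that $\mu(\alpha)=1$. Since $H$ is big, $H\cdot\alpha>0$. We can therefore find an ample $\QQ$-divisor $H'$ with $H'-H$ ample and $H'\cdot\alpha\le2H\cdot\alpha$. Choose an integer $\lambda>0$ such that $K_Y+\lambda H'$ is big, and a smooth divisor $\Delta\sim_\QQ\lambda H'$ with coefficient at most $1/2$. Since $K_Y\cdot\alpha\le-1$, Theorem \ref{main_pairs} gives a very free curve with
\[
\lambda H'\cdot\gamma\le c(n,\tfrac12)\bigl(1+K_Y\cdot\alpha+\lambda H'\cdot\alpha\bigr)\le c(n,\tfrac12)\,\lambda H'\cdot\alpha.
\]
So we can take $c(n)=2c(n,\frac12)$.
\end{proof}

\subsection{Curves with ample tangent bundle, and singular Fano varieties}
Each application comes down to exhibiting a movable class of positive minimal slope.

\begin{proof}[Proof of Corollary \ref{curve}]
Let $\alpha=u_*[C]$ and $\mu_0=\mu_{\min}(u^*T_Y)$. Since $u^*T_Y$ is ample, $\mu_0\ge1/n$. Consider a nonzero map $N\to\Omega_Y^r$ from a line bundle, where $r\ge0$. Let $j$ be its order of vanishing at a general point of $u(C)$. Its $j$-jet is a nonzero map
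\[
u^*N\to u^*\bigl(\Omega_Y^r\otimes\operatorname{Sym}^j\Omega_Y^1\bigr).
\]
In characteristic zero, the target has maximal slope at most $-(r+j)\mu_0$. Hence $N\cdot\alpha\le-r\mu_0$. The case $r=0$ shows that $\alpha$ is movable. Taking $N=\det\shG$ for $\shG\subseteq\Omega_Y^1$ shows that $\mu(\alpha)\ge\mu_0$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{KE}]
Let $\rho\colon Y\to X$ be a resolution, and put $H=-\rho^*K_X$ and $\alpha=H^{n-1}$. The class $\alpha$ is zero on exceptional divisors, so slopes with respect to $\alpha$ can be computed on $X$. Semistability then says that $\mu(\alpha)=H^n/n$. Thus $H\cdot\alpha/\mu(\alpha)=n$, and Theorem \ref{main} applies.
\end{proof}

For Theorem \ref{fano_type} we use two results of Campana and P\u{a}un \cite[Theorems 1.1 and 3.4]{CP}.
\begin{enumerate}
\item[(a)] The part $\shF\subseteq T_Y$ of positive slope in the Harder--Narasimhan filtration with respect to a movable class is the relative tangent sheaf of a rational fibration.
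\item[(b)] Let $\shF$ be the relative tangent sheaf of a suitably prepared birational model $f\colon Y\to Z$ of a fibration. Let $(Y,\Delta_Y)$ be a log smooth klt pair such that $K_Y+\Delta_Y$ is pseudo-effective on the general fiber. Then $-c_1(\shF)+\Delta_Y^{\rm hor}$ is pseudo-effective, where $\Delta_Y^{\rm hor}$ is the horizontal part of $\Delta_Y$.
\end{enumerate}
The argument is a variant of the one used by Ou \cite{Ou} for nef anticanonical divisors.

\begin{proof}[Proof of Theorem \ref{fano_type}]
Let $\rho\colon Y\to X$ be a resolution, and put $\alpha=(\rho^*H)^{n-1}$. Since $\alpha$ is zero on exceptional divisors, we are free to replace $Y$ by a higher model. It suffices to prove that $\mu(\alpha)>0$. Indeed, $\alpha$ is integral, so this forces $\mu(\alpha)\ge1/n$, and Theorem \ref{main} gives the result.

Suppose that $\mu(\alpha)\le0$. Since $-K_Y\cdot\alpha>0$, the sheaf $\shF$ in (a) is neither $0$ nor $T_Y$, and it satisfies
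\begin{equation}\label{quotient}
c_1(T_Y/\shF)\cdot\alpha\le0.
\end{equation}
Let $D$ be a prime divisor on $X$ that does not dominate the base of the corresponding fibration. Since $X$ is of Fano type, there is a klt pair $(X,\Delta)$ with $K_X+\Delta\sim_\QQ0$, such that $D$ has a positive coefficient $a$ in $\Delta$.

On a model as in (b), write $K_Y+\Delta_Y\sim_\QQ E$, where $(Y,\Delta_Y)$ is klt, $\rho_*\Delta_Y=\Delta$, and $E$ is effective and exceptional. Then $\Delta_Y\cdot\alpha=-K_Y\cdot\alpha$, and (b) gives
\[
0\le\bigl(-c_1(\shF)+\Delta_Y^{\rm hor}\bigr)\cdot\alpha\le c_1(T_Y/\shF)\cdot\alpha-a\,D\cdot H^{n-1}.
\]
This contradicts \eqref{quotient}.
\end{proof}

\begin{question}
For an arbitrary rationally connected variety $X\subset\PP^N$, we do not know how to bound $e(H)$ polynomially in terms of $\deg X$. By Theorem \ref{main}, this is now a purely numerical question. Does a resolution of $X$ carry a movable class $\alpha$ with $\mu(\alpha)\ge1$, whose degree is bounded by a polynomial in $\deg X$ that depends only on $\dim X$?
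\end{question}

\end{document}
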